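\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\title{Instability of the Liouville Property for\\ Random Walks on Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Liouville property of a finitely generated group depends on the generating set. More precisely, let $k\geq 3$ and let $Z$ be any $G_\delta$ set of positive probability vectors of length $k$. We construct a finitely generated group with a homomorphism onto $\Z^k$ on which a symmetric, finitely supported, generating measure is Liouville if and only if the normalized vector of variances of its projection lies in $Z$. The $G_\delta$ condition is necessary. In particular, one group has two Cayley graphs such that simple random walk has positive entropy and rate of escape on one of them, while both vanish on the other. We also obtain a group on which entropy and rate of escape, as functions of symmetric weights with fixed support, are discontinuous at the simple random walk of every Cayley graph. The proof uses a family of involutions that commute along the trajectories of one random walk on a tree and anticommute along those of another.
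\end{abstract}

\noindent{\scshape Keywords:} random walk, Liouville property, Poisson boundary, asymptotic entropy, rate of escape, stability problem
\newline{\scshape AMS Mathematics Subject Classification:} 60B15, 60J50, 20F69, 05C81

\section{Introduction}

Let $\Gamma$ be a finitely generated group. We call a probability measure $\mu$ on $\Gamma$ \emph{standard} if it is symmetric and its support is a finite generating set. Multiplying independent $\mu$-distributed elements gives a random walk. Its two basic characteristics are the \emph{asymptotic entropy} $h(\mu)$ of \textsc{Avez} \cite{avez} and the \emph{rate of escape} $\ell(\mu)$. By results of \textsc{Kaimanovich and Vershik} \cite{kv}, \textsc{Derriennic} \cite{derriennic} and \textsc{Varopoulos} \cite{varopoulos}, they vanish together. They do so exactly when $\mu$ is \emph{Liouville}, that is, when all bounded harmonic functions are constant.

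Our starting point is the work of \textsc{Gilch and M\"uller} \cite{gm} on directed covers of graphs. Building on \textsc{Nagnibeda and Woess} \cite{nw}, they proved that on directed covers of finite graphs the entropy exists and is positive precisely for transient walks. On these trees, positivity of the entropy is thus decided by an electrical criterion. Electrical criteria cannot distinguish two standard measures on a group, because their Dirichlet forms are comparable. This is why recurrence and the rough decay of return probabilities depend only on the group, see \textsc{Pittet and Saloff-Coste} \cite{psc}. The \emph{stability problem}, which goes back to \cite{kv}, asks whether the same is true of the Liouville property.

The answer is known to be positive for several classes. No standard measure on a non-amenable group is Liouville. All standard measures are Liouville if the group has subexponential growth, and also if its return probabilities decay sufficiently slowly, see \textsc{Saloff-Coste and Zheng} \cite{scz} and \textsc{Peres and Zheng} \cite{pz}. Linear groups are studied by \textsc{Erschler and Frisch} \cite{ef} and by \textsc{Erschler, Frisch and Rychnovsky} \cite{efr}. For graphs without symmetry the answer is negative, by examples of \textsc{T.~Lyons} \cite{tlyons} and \textsc{Benjamini} \cite{benjamini}. On the side of groups, the closest negative result that we know is due to \textsc{Hermon and Kozma} \cite{hk}: mixing times of finite Cayley graphs of unbounded degree are sensitive to bounded changes of the weights.

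A related question is whether $h$ and $\ell$ are continuous in the weights when the support is a fixed finite generating set; see \textsc{Erschler and Kaimanovich} \cite{ek} and the survey of \textsc{Gilch and Ledrappier} \cite{gl}. On hyperbolic groups both are even analytic, as shown by \textsc{Gou\"ezel} \cite{gouezel}. Discontinuities are known when the support is allowed to vary, see \textsc{Erschler} \cite{erschler}.

We answer both questions in the negative. The main result, Theorem \ref{thm:main}, provides groups on which all standard Liouville measures can be listed, and shows that the list can be prescribed through an arbitrary $G_\delta$ set. The dependence on the generating set is Corollary \ref{cor:gen}, and the discontinuity is Corollary \ref{cor:disc}. We know of no earlier counterexample to either statement, although we cannot exclude very recent independent work.

The mechanism is the following. Consider a walk that adds random multiples of vectors $g_1v,g_2v,\dots$ in a vector space over a finite field. As in \cite{ef,efr}, its entropy is governed by the dimension of the span of these vectors. We attach an involution $e_x$ to each vertex $x$ of a tree, and let $e_x$ and $e_y$ commute or anticommute according to the letter frequencies on the geodesic from $x$ to $y$. Each $e_x$ defines an operator that shifts its two eigenspaces in opposite directions. A product of $n$ commuting shifts moves a typical vector by about $\sqrt n$, whereas anticommuting involutions produce a displacement of order $n$. So the dimension of the span depends on the weights of the walk by an arbitrarily large factor (Theorem \ref{thm:level}). We take a tensor product of such pieces over infinitely many scales, and return to finitely supported measures by Theorem \ref{thm:transfer}.

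Several ingredients are borrowed. Detecting the weights by the singularity of harmonic measures on a tree is the idea behind the examples in \cite{tlyons,benjamini}. Algebras with mixed commutation signs were used by \textsc{Speicher} \cite{speicher} and \textsc{Biane} \cite{biane}. The permutation action on a star is that of \textsc{Houghton}'s groups \cite{houghton}. Placing infinitely many generators at sparse points of a Schreier graph goes back to \textsc{Neumann and Neumann} \cite{nn}; see \textsc{Bartholdi and Erschler} \cite{be} and, for related multi-scale constructions, \textsc{Brieussel and Zheng} \cite{bz}.

Section \ref{sec:prelim} fixes notation and introduces the groups. Section \ref{sec:results} states the results together with examples, and Section \ref{sec:proofs} contains the proofs.

\section{Preliminaries}\label{sec:prelim}

Our general reference for random walks and electrical networks is \cite{lp}.

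\subsection{Notations and Definitions}

Let $\mu$ be a probability measure on a countable group. We write $X_t$ for the product, from left to right, of $t$ independent $\mu$-distributed elements, and $H$ for Shannon entropy. If $H(\mu)<\infty$, then $h(\mu):=\lim_t H(X_t)/t=\inf_t H(X_t)/t$. For standard $\mu$ we put $\ell(\mu):=\lim_t \E|X_t|/t$ with respect to a fixed word metric. A function $f$ is \emph{harmonic} if $f(g)=\sum_{g'}f(gg')\mu(g')$ for all $g$. We use three known facts.

\begin{itemize}
\item[(F1)] Let $\mu$ be symmetric, with generating support and $H(\mu)<\infty$. Then $\mu$ is Liouville if and only if $h(\mu)=0$. Moreover, $-\frac1t\log\mu^{*t}(X_t)\to h(\mu)$ almost surely \cite{kv,derriennic}.
\item[(F2)] A standard measure satisfies $h(\mu)>0$ if and only if $\ell(\mu)>0$; see \cite{varopoulos} and \cite[Chapter 14]{lp}.
\item[(F3)] Let $P$ be an irreducible, symmetric, locally finite stochastic matrix, and put $\cE(f):=\frac12\sum_{x,y}P(x,y)(f(x)-f(y))^2$. Let $B$ be a non-empty set of states and $a\notin B$. Assume that $P$ is recurrent or that $B$ has finite complement. Then the probability, starting from $a$, to reach $B$ before returning to $a$ equals $\min\{\cE(f): f(a)=0,\ f|_B=1\}$. The minimum is attained by $u(x)=\P_x[B\text{ is hit before }a]$. It is at least the reciprocal of the resistance $\sum_j 1/P(x_{j-1},x_j)$ of any path from $a$ to $B$ \cite[Chapters 2 and 9]{lp}.
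\end{itemize}

Throughout, $k\geq3$ is fixed and $\Delta:=\{p\in(0,1)^k:\sum_i p_i=1\}$. We denote by $\K$ the field with three elements and by $\F$ the free group on $s_1,\dots,s_k$, with indices read modulo $k$. For a word $w$, let $\theta_i(w)$ be the exponent sum of $s_i$. For $a\in\Z$, let $L_i(w,a)$ be the exponent sum of those letters $s_{i+1}^{\pm1}$ of $w$ whose preceding prefix $w'$ has $\theta_i(w')=a$.

\subsection{Labelled Stars}\label{sec:stars}

The \emph{star} $\X$ consists of $k$ copies of $\Z$, called \emph{lines}, glued at their origins to a vertex $o$. Line $i$ is formed by $o$ and two \emph{rays} $(i,+)$ and $(i,-)$. We write $|x|$ for the distance from $x$ to $o$. The group $\F$ acts on $\X$ from the right: $s_i$ translates line $i$ by $+1$ and fixes all other vertices.

A \emph{labelling} is a map $\lambda$ from $\X\setminus\{o\}$ to a group $G$ generated by its values. A vertex $y$ with $\lambda(y)\ne1$ is a \emph{mark}, and $\lambda(y)$ is its \emph{label}. We let $\F$ act on $G\times\X$ by
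$$
(g,x)s_j:=\begin{cases}(g\lambda(x),x), & \text{if $x\neq o$ lies on line $j-1$,}\\ (g,xs_j), &\text{otherwise,}\end{cases}
$$
and denote by $\Gamma(\lambda)$ the resulting permutation group. The action commutes with left multiplication by $G$. Hence the image of $w$ in $\Gamma(\lambda)$ is determined by the pairs $(1,x)w=:(c(x,w),xw)$, $x\in\X$. Looking at distant vertices, we see that $\theta=(\theta_1,\dots,\theta_k)$ defines a homomorphism of $\Gamma(\lambda)$ onto $\Z^k$.

We think of a \emph{particle} that starts at $x$ and reads $w$ letter by letter. It \emph{uses} a mark $y$ on line $i$ whenever it reads $s_{i+1}^{\pm1}$ while sitting at $y$. Then $c(x,w)$ is the ordered product of the corresponding factors $\lambda(y)^{\pm1}$. In particular, if the particle stays on a ray of line $i$ and meets no mark other than $y$ on that ray, then
\begin{equation}\label{eq:far}
c(x,w)=\lambda(y)^{L_i(w,y-x)}.
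\end{equation}

A labelling is \emph{sparse} if the following holds on each ray.
\begin{itemize}
\item[(S1)] The distances $d_1<d_2<\dots$ of the marks from $o$ satisfy $d_{j+1}\geq\frac32d_j$.
\item[(S2)] The labels of the first $j$ marks generate a group of order at most $4^j$.
\end{itemize}
By (S1), a vertex $x$ with $|x|>5R$ has at most one mark within distance $R$.

Two words are \emph{equivalent} if they induce the same permutation of $\X$ and have the same numbers $L_i(\cdot,a)$ modulo $2$. For $r\in\N$, a symmetric probability measure $\mu$ on $\F$ is \emph{$r$-admissible} if
\begin{itemize}
\item each $w\in\supp\mu$ has length at most $r$ and mass at least $1/r$, and
\item each $s_i^{\pm1}$ is equivalent to a product of at most $r$ elements of $\supp\mu$.
\end{itemize}
This notion does not refer to a labelling. For a measure on $\F$ or on $\Gamma(\lambda)$ we put
\begin{equation}\label{eq:p}
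\sigma_i^2:=\sum_w\mu(w)\,\theta_i(w)^2,\qquad p(\mu):=\frac{(\sigma_1^2,\dots,\sigma_k^2)}{\sigma_1^2+\dots+\sigma_k^2}.
\end{equation}
If $\mu$ is $r$-admissible, then $1/r\leq\sigma_i^2\leq r^2$.

Let the particle read independent words with an $r$-admissible law $\mu$; each word is one \emph{step}. Its positions after the steps form a symmetric irreducible Markov chain on $\X$, which is recurrent by Lemma \ref{lem:exc} below. An \emph{excursion} is the sequence of steps between two consecutive visits of this chain to $o$. For the particle started at $o$, let $Y_j\in G$ be the product of the factors collected during the first $j$ excursions. Then $(Y_j)_{j\geq0}$ is a random walk on $G$, the \emph{induced walk}. Its step distribution $\nu$ is symmetric, by time reversal.

\section{Results}\label{sec:results}

\subsection{Classification of Liouville Measures}

\begin{thm}\label{thm:main}
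Let $k\geq3$ and let $Z\subseteq\Delta$ be a $G_\delta$ set. There is a group $\Gamma_Z$ generated by $s_1,\dots,s_k$, on which the exponent sums define a homomorphism $\theta$ onto $\Z^k$ with locally finite kernel, such that for every standard measure $\mu$ on $\Gamma_Z$,
$$
\mu\text{ is Liouville}\iff h(\mu)=0\iff\ell(\mu)=0\iff p(\mu)\in Z.
$$
\end{thm}

\begin{rem}
No other sets $Z$ can occur. For $p\in\Delta$, let $\mu_p$ give mass $p_i/2$ to each of $s_i^{\pm1}$, so that $p(\mu_p)=p$. On any group, $p\mapsto h(\mu_p)$ is an infimum of continuous functions. Its zero set is therefore the intersection of the open sets $\{p:h(\mu_p)<1/n\}$.
\end{rem}

\subsection{Generating Sets and Continuity}

\begin{cor}\label{cor:gen}
There is an elementary amenable group with finite symmetric generating sets $S\subset S'$ such that simple random walk is Liouville for $S$ but not for $S'$. There is also such a group with the roles of $S$ and $S'$ reversed. In particular, the Liouville property is not a quasi-isometry invariant of Cayley graphs.
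\end{cor}

For a finite symmetric generating set $S$, let $\mathcal P(S)$ be the open simplex of symmetric probability measures with support $S$.

\begin{cor}\label{cor:disc}
There is a finitely generated group such that the following holds for every finite symmetric generating set $S$.
\begin{enumerate}
\item Lebesgue almost every measure in $\mathcal P(S)$ is Liouville.
\item No measure in $\mathcal P(S)$ with rational weights is Liouville.
\item The functions $h$ and $\ell$ on $\mathcal P(S)$ are discontinuous at every measure with rational weights, in particular at the uniform one.
\end{enumerate}
\end{cor}

\begin{ex}
Let $Z$ be a $G_\delta$ set of Lebesgue measure zero that contains the rational points of $\Delta$. Then every Cayley graph of $\Gamma_Z$ is Liouville, but $\mu_p$ has positive rate of escape for almost every $p$. So even the knowledge of all Cayley graphs does not decide the Liouville property of weighted walks.
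\end{ex}

\begin{rem}
Our construction says nothing about stability within the classes of solvable or of finitely presented groups.
\end{rem}

\subsection{The Induced Walk}

Theorem \ref{thm:main} rests on two results about induced walks. The first allows us to work with an infinitely generated group $G$.

\begin{thm}\label{thm:transfer}
Let $\lambda$ be a sparse labelling, and let $\mu$ be an $r$-admissible measure whose image $\bar\mu$ in $\Gamma(\lambda)$ is standard. Then $\supp\nu$ generates $G$, the entropy $H(\nu)$ is finite, and $\bar\mu$ is Liouville if and only if $\nu$ is Liouville.
\end{thm}

The second provides one scale of the construction. For measures of one kind, the vectors $Y_jv$ have no long-range linear dependence. For measures of the other kind, they span a space whose dimension is a tiny fraction of the elapsed time. It is essential that $J$ does not depend on $\kappa$, and that $J'$ is arbitrary.

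\begin{thm}\label{thm:level}
For all $r\in\N$ and $\eps\in(0,1)$ there is $J=J(r,\eps)\in\N$ with the following property. Let $A,B\subset\Delta$ be disjoint compact sets, let $D\geq J$ and $J'\geq1$ be integers, and let $\kappa>0$. Then there are an integer $b$, a finite-dimensional $\K$-vector space $W$, a vector $v\neq0$ in $W$, and a labelling with values in $\mathrm{GL}(W)$ such that:
\begin{enumerate}
\item All marks $y$ satisfy $D\leq|y|\leq b$, and all labels have order two. Each of the rays $(1,+),\dots,(k,+),(1,-)$ carries exactly one mark. The remaining marks lie on $(2,-)$, satisfy {\rm(S1)}, and have labels that commute up to sign.
\item If $\mu$ is $r$-admissible and $p(\mu)\in B$, then
$$\P\bigl[v\in\spn\{Y_jv: JD\leq j\leq J'b\}\bigr]\leq\eps.$$
\item There is a family of at most $e^{\kappa b}$ pairs $(E,g)$, with $g\in\mathrm{GL}(W)$ and $E\subseteq W$ a subspace of dimension at most $\kappa b$, with the following property. If $\mu$ is $r$-admissible and $p(\mu)\in A$, then with probability at least $1/2$ some pair in the family satisfies $Y_b=g$ and $g'v\in E$ for all the partial products $g'$ that occur during the first $b$ excursions while the particle is within distance $1$ of $o$.
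\end{enumerate}
\end{thm}

Here partial products are taken letter by letter.

\section{Proofs}\label{sec:proofs}

\subsection{Estimates for Excursions}

We call $\{x:|x|\leq r+1\}$ the \emph{core}. A step that starts in the core is a \emph{core step}. During any other step the particle stays on one ray, at distance at least $2$ from $o$.

\begin{lem}\label{lem:exc}
There are constants $0<c\leq1\leq C$, depending only on $k$ and $r$, such that the following holds for every $r$-admissible $\mu$.
\begin{enumerate}
\item An excursion reaches $\{|x|\geq d\}$ with probability at most $C/d$. In particular, the chain is recurrent. From any core vertex, this set is reached before $o$ with probability at most $Cd^{-1/2}$.
\item From any starting point, the probability of more than $j$ core steps before the next visit to $o$ is at most $Ce^{-cj}$.
\item Let $M$ be a finite non-empty set of marks on a ray of line $i$, the nearest being at distance $d\geq C$. An excursion uses a mark of $M$ with probability at most $C/d$. The probability $\pi(M)$ that the total number of such uses is odd is at least $c/d$. If $M$ consists of one mark, then
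$$\Bigl|\pi(M)-\frac{\sigma_i^2}{4d}\Bigr|\leq Cd^{-3/2}.$$
\end{enumerate}
\end{lem}

\begin{proof}
All implicit constants depend only on $k$ and $r$. Positive transition probabilities are at least $1/r$, and by admissibility neighbours in $\X$ are joined by at most $r$ transitions. So from the core, $o$ is reached in a bounded number of steps with probability bounded below. This gives 2.

The function $\min\{|x|/d,1\}$ has energy $O(1/d)$, which gives the first bound in 1 by (F3). The minimizer $u$ has energy $O(1/d)$ too. Hence it changes by $O(d^{-1/2})$ along each transition, and so $u=O(d^{-1/2})$ on the core.

The first claim in 3 follows from 1. For the others, consider the chain on $\X\times\Z/2\Z$ whose second coordinate counts the uses of marks in $M$. If $d>2r^2$, equivalent words of length at most $r^2$ act in the same way on this set. Indeed, a particle with $|x|\leq r^2$ reaches no mark of $M$, and for other particles the parity is determined by the numbers $L_i(\cdot,a)$. Going from $o$ to the nearest mark, using it and coming back takes $2d+1$ letters. So $(o,0)$ and $(o,1)$ are joined by at most $r(2d+1)$ transitions. The chain is irreducible and recurrent, and $\pi(M)$ is the probability to reach $(o,1)$ before returning to $(o,0)$. By (F3), $\pi(M)\geq 1/(r^2(2d+1))$.

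Now let $M=\{y\}$. Put $f(x,0):=\frac12\min\{|x|/(d-r),1\}$ on the ray of $y$, put $f(x,0):=0$ elsewhere, and let $f(x,1):=1-f(x,0)$. A step that uses $y$ starts and ends at points where $f=1/2$. Therefore
$$\cE(f)=\frac{\sigma_i^2}{4d}+O(d^{-2}).$$
Let $V$ be the set of states within distance $2r$ of $o$ or $y$. Since $\mu$ is symmetric, $(I-P)f$ vanishes outside $V$, and it is $O(1/d)$ on $V$. Let $u$ be the minimizer in (F3). It changes by $O(d^{-1/2})$ along each transition, and $u(x,0)+u(x,1)=1$. As $(y,0)$ and $(y,1)$ are joined by at most $r$ transitions, we get $f-u=O(d^{-1/2})$ on $V$. By minimality $\cE(u,f-u)=0$, and hence
$$\cE(f)-\pi(M)=\cE(f,f-u)=\sum_{V}(f-u)\,(I-P)f=O(d^{-3/2}).\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}}

In this proof, $C$ denotes changing constants that depend only on $k$ and $r$.

\medskip\noindent\emph{Step 1: support and entropy of $\nu$.}
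The orbit of $(1,o)$ contains $(\lambda(y),o)$ for each mark $y$, and hence all of $G\times\{o\}$. Since $\supp\bar\mu$ generates $\Gamma(\lambda)$ as a semigroup, every element of $G$ is a product of elements of $\supp\nu$.

By (S1) and (S2), the labels on one ray within distance $d$ of $o$ generate a group of order at most $(d+2)^C$. Consider a piece of trajectory that stays within distance $d$ and contains at most $N$ core steps. Each core step contributes at most $r$ factors, and each of the at most $N+1$ remaining stretches stays on one ray. So the product along the piece lies in a deterministic set of size at most
\begin{equation}\label{eq:count}
\exp\bigl(C(N+1)\log(d+2)\bigr).
\end{equation}
Now let $N$ and $d$ be the number of core steps and the maximal distance of an excursion. By Lemma \ref{lem:exc},
$$H(\nu)\leq H(N)+H(d)+C\,\E\bigl[(N+1)\log(d+2)\bigr]<\infty.$$

\noindent\emph{Step 2: if $\bar\mu$ is Liouville, so is $\nu$.}
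Let $\varphi$ be a bounded $\nu$-harmonic function. Put $\tilde\varphi(g,x):=\E\,\varphi(g\xi^x)$, where $\xi^x$ is the product collected by the particle from $x$ until it first is at $o$ (so $\xi^o=1$). By the Markov property and the harmonicity of $\varphi$, the function $\tilde\varphi$ is harmonic on $G\times\X$. So $\gamma\mapsto\tilde\varphi((1,o)\gamma)$ is bounded and $\bar\mu$-harmonic. It takes every value of $\varphi$.

\medskip\noindent\emph{Step 3: $h(\bar\mu)\leq h(\nu)$.}
By (F1), this will finish the proof. Fix $b\in\N$. Let $t$ be large, put $R:=\lceil t^{2/3}\rceil$, and let $w$ be the concatenation of the first $t$ steps, with image $X_t\in\Gamma(\lambda)$.

Follow the particle from $x$, for each $x$ with $|x|\leq5R$. After an initial piece leading to $o$, its trajectory consists of independent excursions. Group these into blocks of $b$ excursions. The products $B_1^x,B_2^x,\dots$ along the blocks are independent with law $\nu^{*b}$. Let $M^x$ be the number of blocks completed by time $t$, and put $\mathbf B^x:=(B_1^x,\dots,B^x_{M^x})$. Then
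$$c(x,w)=g^x\,B_1^x\cdots B^x_{M^x}\,\hat g^x,$$
where $g^x$ comes from the initial piece (cut at time $t$) and $\hat g^x$ from the incomplete block.

Let $\Omega_t$ be the event that all prefixes of $w$ have $|\theta_i|\leq R$ for all $i$, and that for each $|x|\leq 5R$ neither the initial piece nor any of the first $t$ excursions has more than $\log^2t$ core steps. By Kolmogorov's inequality and Lemma \ref{lem:exc}.2, $\P[\Omega_t]\to1$.

On $\Omega_t$, a particle with $|x|>5R$ stays on its ray and has at most one mark within reach. By (\ref{eq:far}), the action of $w$ on all these particles is determined by the numbers $\theta_i(w)$ and $L_i(w,a)$, $|a|\leq R$. To determine $X_t$ we need in addition $xw$, $g^x$, $\hat g^x$ and $\mathbf B^x$ for $|x|\leq5R$. By (\ref{eq:count}), the data other than the $\mathbf B^x$ take at most $\exp(CbR\log^3t)$ values on $\Omega_t$. As $X_t$ takes at most $r^t$ values in all,
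\begin{equation}\label{eq:HX}
H(X_t)\leq\log2+CbR\log^3t+\P[\Omega_t^c]\,t\log r+\sum_{|x|\leq5R}H(\mathbf B^x).
\end{equation}

Give each sequence $(g_1,\dots,g_j)$ with $0\leq j\leq t$ the weight $(t+1)^{-1}\prod_i\nu^{*b}(g_i)$. These weights sum to $1$, so Gibbs' inequality yields
\begin{align*}
H(\mathbf B^x)&\leq\log(t+1)+\sum_{i\geq1}\E\bigl[-\mathbf 1_{\{M^x\geq i-1\}}\log\nu^{*b}(B_i^x)\bigr]\\
&=\log(t+1)+(\E M^x+1)\,H(\nu^{*b}).
\end{align*}
Here we used that $\{M^x\geq i-1\}$ is decided before block $i$ starts. At each time exactly one particle is at $o$, and therefore $b\sum_xM^x\leq t$. Dividing (\ref{eq:HX}) by $t$ and letting $t\to\infty$ gives $h(\bar\mu)\leq H(\nu^{*b})/b$. Now let $b\to\infty$.\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:level}}

We need two lemmas. The first says that the weights of a walk on a tree can be read off from its position, without knowing the time. Let $\Phi$ be the free product of $k$ groups of order two, with generators $a_1,\dots,a_k$. Under $\P_p$, let $(\zeta_t)$ be the random walk on $\Phi$ with step $a_i$ chosen with probability $p_i$.

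\begin{lem}\label{lem:test}
Let $A,B\subset\Delta$ be disjoint compact sets. There is a set $\Sigma=\Sigma^{-1}\subseteq\Phi\setminus\{1\}$ such that, as $t\to\infty$,
$$\sup_{p\in A}\P_p\bigl[\zeta_t\in\Sigma\cup\{1\}\bigr]\to0\quad\text{and}\quad\sup_{p\in B}\P_p[\zeta_t\notin\Sigma]\to0.$$
\end{lem}

\begin{proof}
We use the Markov structure of the harmonic measure, due to \textsc{Dynkin and Malyutov} \cite{dm}. The matrix $q_p$ below is the transition matrix of the cone types at exit times in \cite{nw,gm}, for the directed cover of the complete graph. We derive what is needed.

For $u>0$, let $f_i\in(0,1)$ solve $uf_i=p_i(1-f_i^2)$, and put $\omega_i:=f_i/(1+f_i)<1/2$. As $u$ runs from $0$ to $\infty$, the sum $\sum_i\omega_i$ decreases strictly from $k/2$ to $0$. Fix the value $u=u(p)$ for which it equals $1$. Then
$$q_p(i,j):=\omega_j/(1-\omega_i)\quad(j\neq i),\qquad q_p(i,i):=0,$$
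is a stochastic matrix. All these quantities are continuous in $p$. Since $k\geq3$, the matrix $q_p$ determines the ratios $\omega_j/\omega_l$, hence the $f_i$, and hence $p$.

For a reduced word $x=a_{i_1}\cdots a_{i_n}$ put $f(x):=f_{i_1}\cdots f_{i_n}$, with $f(1)=1$. We have $1-\sum_jp_jf_j=u\sum_j\omega_j=u$ and $p_i/f_i-p_if_i=u$. Hence $f=u\mathbf 1_{\{1\}}+Pf$, where $P$ is the transition operator of $(\zeta_t)$. Iterating gives
\begin{equation}\label{eq:green}
\sum_t\P_p[\zeta_t=x]\leq\frac{f(x)}u,\quad\text{where}\quad f(x)\leq 2\,\omega_{i_1}q_p(i_1,i_2)\cdots q_p(i_{n-1},i_n)\ \text{ if }n\geq1.
\end{equation}

Let $N_{ij}$ count the occurrences of $a_ia_j$ in $x$, and put $N_i:=\sum_jN_{ij}$. Call $x$ \emph{$p$-typical} if $|N_{ij}-q_p(i,j)N_i|\leq n^{2/3}$ for all $i,j$. Under the chain $q_p$, these differences are martingales with increments bounded by $1$. By Azuma's inequality and (\ref{eq:green}), the walk ever visits a word of length $n$ that is not $p$-typical with probability at most $4k^2u^{-1}\exp(-n^{1/3}/2)$. Moreover, even return probabilities are non-increasing, so the Cauchy--Schwarz inequality and (\ref{eq:green}) give
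$$\P_p[\zeta_t=x]\leq\P_p[\zeta_{2\lfloor t/2\rfloor}=1]\leq 2/(ut).$$
Finally, $\zeta_t^{-1}$ has the same law as $\zeta_t$. So for each $n_0$, with probability tending to $1$ uniformly in $p\in A\cup B$, we have $|\zeta_t|\geq n_0$ and both $\zeta_t$ and $\zeta_t^{-1}$ are $p$-typical.

Suppose that a word of large length $n$ is typical for some $p\in A$ and for some $p'\in B$. One of the $N_i$ is at least $(n-1)/k$, and $N_j\geq N_{ij}-1$ for $j\neq i$. So all $N_j$ are at least $c'n$, with $c'>0$ depending only on $A$. Then all entries of $q_p-q_{p'}$ are at most $2n^{-1/3}/c'$ in modulus. By compactness and the injectivity of $p\mapsto q_p$, this is impossible for $n\geq n_0$, say. We let $\Sigma$ be the set of all $x$ with $|x|\geq n_0$ such that each of $x$ and $x^{-1}$ is typical for some element of $B$.
\end{proof}

We turn to the algebra. Let $Q$ be a finite group of order $m$, and let $\bar\Sigma=\bar\Sigma^{-1}\subseteq Q\setminus\{1\}$. Let $\cC$ be the $\K$-algebra with generators $e_x$, $x\in Q$, and relations
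$$e_x^2=1,\qquad e_xe_y=\begin{cases}-e_ye_x,&\text{if }x^{-1}y\in\bar\Sigma,\\ \phantom{-}e_ye_x,&\text{otherwise.}\end{cases}$$
It is a twisted group algebra of $(\Z/2\Z)^Q$. The ordered products $e_I=\prod_{x\in I}e_x$, $I\subseteq Q$, form a basis, and $e_Ie_{I'}=\pm e_{I\triangle I'}$.

For $N\geq3$ let $W:=\cC[z]/(z^N-1)$, with $z$ central. Let $\iota$ be the automorphism of $W$ that fixes $\cC$ and inverts $z$. For $q\in Q$, let $\alpha_q$ be the automorphism that fixes $z$ and sends $e_x$ to $e_{qx}$. For $x\in Q$ and $f\in W$ define
$$R_xf:=fe_x,\qquad U_xf:=T_x\,\iota(f),\qquad\text{where }\ T_x:=z\,\frac{1+e_x}2+z^{-1}\,\frac{1-e_x}2.$$
Since $\iota(T_x)=T_x^{-1}$, both $R_x$ and $U_x$ are $\K$-linear maps of order two. They satisfy
\begin{equation}\label{eq:rel}
\alpha_qU_x=U_{qx}\alpha_q,\qquad\alpha_qR_x=R_{qx}\alpha_q,\qquad R_xU_y=U_yR_x,\qquad R_xR_y=\pm R_yR_x.
\end{equation}

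\begin{lem}\label{lem:alg}
Let $x_1,\dots,x_n\in Q$, and put $E_j:=U_{x_1}\cdots U_{x_j}\,\cC$ for $0\leq j\leq n$.
\begin{enumerate}
\item If $x_j^{-1}x_{j+1}\in\bar\Sigma$ for all $j<n$, and $N>2n$, then the sum $E_0+\dots+E_n$ is direct.
\item If $x_i^{-1}x_j\notin\bar\Sigma\cup\{1\}$ for all $i<j$, then $\dim(E_0+\dots+E_n)\leq5\sqrt n\,2^m$.
\end{enumerate}
\end{lem}

\begin{proof}
For $f\in\cC$ we have
\begin{equation}\label{eq:prod}
U_{x_1}\cdots U_{x_j}f=T_{x_1}T_{x_2}^{-1}T_{x_3}\cdots T_{x_j}^{\pm1}f.
\end{equation}
The $i$-th factor is $zP_i+z^{-1}(1-P_i)$, with the idempotent $P_i=(1+(-1)^{i-1}e_{x_i})/2$.

1. Let $e,e'$ be anticommuting involutions, and let $P=(1\pm e)/2$ and $P'=(1\pm e')/2$ with arbitrary signs. Then $P'eP'=e(1-P')P'=0$, so $P'PP'=P'/2$. Hence multiplication by $P$ is injective on $P'\cC$. The coefficients of $z^j$ and $z^{-j}$ in (\ref{eq:prod}) are
$$P_1\cdots P_jf\quad\text{and}\quad(1-P_1)\cdots(1-P_j)f.$$
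They can both vanish only if $P_jf=(1-P_j)f=0$, that is, only if $f=0$. Elements of $E_0+\dots+E_{j-1}$ contain neither $z^j$ nor $z^{-j}$. So the sum is direct.

2. The $e_{x_i}$ generate a copy of the group algebra of $(\Z/2\Z)^n$, over which $\cC$ is a free left module. So $\cC$ is the sum of $2^n$ joint eigenspaces of equal dimension, indexed by $\eta\in\{\pm1\}^n$. On the eigenspace $\eta$, the expression (\ref{eq:prod}) equals $z^{S_j}f$ with $S_j=\sum_{i\leq j}(-1)^{i-1}\eta_i$. For uniformly chosen $\eta$, the sequence $(S_j)$ is a simple random walk on $\Z$. By Doob's inequality, the dimension is at most
$$2^m\,\E\bigl[1+2\max_{j\leq n}|S_j|\bigr]\leq2^m(1+4\sqrt n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
\emph{Step 1: parameters.} Let $c,C$ be as in Lemma \ref{lem:exc}. By dominated convergence we can choose an integer $J\geq\max\{5,2C\}$, depending only on $k$, $r$ and $\eps$, with
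\begin{equation}\label{eq:J}
\frac{2\cdot4^C}{c}\sum_{i\geq1}(4/5)^i\exp\bigl(-cJ(5/8)^i\bigr)\leq\frac\eps4.
\end{equation}
Now let $A,B,D,J',\kappa$ be given. Put $\delta:=\eps/(40r)$. Choose an integer $K$ with $20r/(\delta\sqrt K)\leq\kappa$, and set
$$K':=4r^2K,\qquad\beta:=\min\Bigl\{\frac1{8K'^2},\ \frac{\eps}{4r^2J'K}\Bigr\}.$$
Apply Lemma \ref{lem:test} to disjoint compact neighbourhoods $A',B'$ of $A,B$. We obtain a set $\Sigma$ and a time $t_0\geq1$ such that both suprema are at most $\beta/3$ for $t\geq t_0$. Choose integers $\Lambda\geq6t_0/\beta$ and $t_1\geq6kr^3\Lambda K'/\beta$.

The group $\Phi$ is infinite and residually finite. So it has finite quotients $Q$ of arbitrarily large order $m$ into which the ball of radius $t_1$ injects. Let $\bar\Sigma$ be the image of the part of $\Sigma$ in this ball. Put
$$d:=\lfloor\delta2^m/\Lambda\rfloor,\qquad b:=K\Lambda d,\qquad N:=2J'b+1.$$
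Let $W$ be as above and $v:=1$. We show that any sufficiently large $m$ works. From now on, $o(1)$ refers to $m\to\infty$ with the earlier parameters fixed, and is uniform over $r$-admissible $\mu$.

\medskip\noindent\emph{Step 2: the labelling.}
On the ray $(i,+)$ we put the label $\alpha_{a_i}$ at distance $d$. On $(1,-)$ we put the label $U:=U_1$ at distance $\Lambda d$. We call these $k+1$ marks \emph{slow}. On $(2,-)$ we put the labels $R_x$, $x\in Q$, in any order, at the distances $d_1:=D$ and $d_{i+1}:=\lceil3d_i/2\rceil$. We call these $m$ marks \emph{fast}. Since $D\geq5$, we have $d_i\leq(8/5)^iD$, so $md_m=o(d)$. Statement 1 follows.

\medskip\noindent\emph{Step 3: the slow marks.}
Call an excursion \emph{irregular} if it visits $\{|x|\geq d-r\}$, then the core, and then $\{|x|\geq d-r\}$ again. By Lemma \ref{lem:exc}.1 this has probability $O(d^{-3/2})$. So with probability $1-o(1)$ the first $J'b$ excursions are all regular. In a regular excursion, all uses of slow marks occur during a single stretch on one ray, at distance at least $2$ from $o$. Hence at most one slow mark is used, and no other mark is used in between.

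We say that an excursion \emph{activates} a slow mark if it is regular and uses the mark an odd number of times. Let $\pi_i$ and $\pi_0$ be the probabilities of activating $\alpha_{a_i}$ and $U$. By Lemma \ref{lem:exc}.3,
$$\pi_i=(1+o(1))\frac{\sigma_i^2}{4d}\quad(1\leq i\leq k),\qquad\pi_0=(1+o(1))\frac{\sigma_1^2}{4\Lambda d}.$$
For large $m$ this gives
\begin{equation}\label{eq:pi}
\frac1{5r\Lambda d}\leq\pi_0\leq\frac{r^2}{\Lambda d},\qquad\frac{\pi_0}{\pi_1}\leq\frac2\Lambda,\qquad\frac{\pi_1+\dots+\pi_k}{\pi_0}\leq2kr^3\Lambda.
\end{equation}
Moreover, the normalization $p'$ of $(\pi_1,\dots,\pi_k)$ lies in $A'$ if $p(\mu)\in A$, and in $B'$ if $p(\mu)\in B$.

The activated labels form an i.i.d.\ sequence. Let $x_l\in Q$ be the product of the letters $a_i$ activated before the $l$-th activation of $U$. Let $l<l'\leq l+K'$. Then $x_l^{-1}x_{l'}$ is independent of the excursions up to the $l$-th activation of $U$. It is distributed as the image of $\zeta_\vartheta$ under $\P_{p'}$, where $\vartheta$ is independent of the walk and is a sum of $l'-l$ geometric variables. By (\ref{eq:pi}), $\P[\vartheta<t_0]\leq2t_0/\Lambda\leq\beta/3$ and $\P[\vartheta>t_1]\leq\E\vartheta/t_1\leq\beta/3$. Therefore
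\begin{equation}\label{eq:types}
\begin{aligned}
\P\bigl[x_l^{-1}x_{l'}\in\bar\Sigma\cup\{1\}\bigr]&\leq\beta\quad\text{if }p(\mu)\in A,\\
\P\bigl[x_l^{-1}x_{l'}\notin\bar\Sigma\bigr]&\leq\beta\quad\text{if }p(\mu)\in B.
\end{aligned}
\end{equation}
Finally, suppose that all excursions up to the current one are regular. By (\ref{eq:rel}), a partial product taken within distance $1$ of $o$, after $l$ activations of $U$, has the form
\begin{equation}\label{eq:normal}
\pm U_{x_1}\cdots U_{x_l}\,R_I\,\alpha_q,
\end{equation}
where $q\in Q$ and $R_I$ is right multiplication by some $e_I$. It maps $v$ into $E_l=U_{x_1}\cdots U_{x_l}\cC$.

\medskip\noindent\emph{Step 4: proof of statement 3.}
Our family consists of the pairs $(E_0+\dots+E_{K'},g)$, where $x_1,\dots,x_{K'}$ is any sequence satisfying the hypothesis of Lemma \ref{lem:alg}.2 and $g$ has the form (\ref{eq:normal}) with $l\leq K'$. For large $m$ we have $b\geq K\delta2^{m-1}$. So the dimensions are at most $10r\sqrt K\,2^m\leq\kappa b$, and the number of pairs is at most $m^{K'+1}(K'+1)2^{m+1}\leq e^{\kappa b}$.

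Let $p(\mu)\in A$. The first $b$ excursions activate $U$ more than $K'$ times with probability at most $b\pi_0/K'\leq1/4$. By (\ref{eq:types}), the random sequence $x_1,\dots,x_{K'}$ violates the hypothesis of Lemma \ref{lem:alg}.2 with probability at most $K'^2\beta\leq1/8$. Irregular excursions contribute $o(1)$. So statement 3 follows from (\ref{eq:normal}).

\medskip\noindent\emph{Step 5: the fast marks.}
Let $I_j\subseteq Q$ be the set of those $x$ for which $R_x$ has been used an odd number of times in the first $j$ excursions. This is a random walk on $(\Z/2\Z)^Q$. Characters correspond to sets $M$ of fast marks. There are $2^{m-i}$ such sets whose nearest mark is at distance $d_i$. By Lemma \ref{lem:exc}.3 and $D\geq2C$, their Fourier coefficients $1-2\pi(M)$ lie in $[0,e^{-c/d_i}]$. Hence
\begin{equation}\label{eq:fourier}
\max_I\P[I_j=I]\leq2^{-m}+\sum_{i=1}^m2^{-i}e^{-cj/d_i}.
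\end{equation}
At time $j_0:=\lceil md_m/c\rceil$, the right-hand side is at most $2^{1-m}$. Note that $j_0=o(d)$.

After any visit to $\emptyset$, the walk $(I_j)$ stays there for $D$ further excursions with probability at least $(1-C/D)^D\geq4^{-C}$. Using (\ref{eq:fourier}) and then (\ref{eq:J}), we obtain
\begin{align}
\P\bigl[I_j=\emptyset\text{ for some }j\in[JD,j_0]\bigr]&\leq\frac{4^C}D\sum_{j=JD}^{j_0+D}\P[I_j=\emptyset]\nonumber\\
&\leq o(1)+\frac{4^C}{D}\sum_{i=1}^m2^{-i}\,\frac{2d_i}{c}\,e^{-cJD/d_i}\leq\frac\eps4+o(1).\label{eq:early}
\end{align}

\noindent\emph{Step 6: proof of statement 2.}
Call $j$ a \emph{return} if the first $j$ excursions are regular, none of them activates $U$, and $Y_jv=\pm v$. Let $\Omega$ be the event that the first $j_0$ excursions use no slow mark. Since $j_0=o(d)$, it has probability $1-o(1)$. On $\Omega$ we have $Y_j=\pm R_{I_j}$ for $j\leq j_0$, so returns in $[JD,j_0]$ are controlled by (\ref{eq:early}).

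For $j>j_0$ write $Y_j=Y_{j_0}Y'$. If the excursions $j_0+1,\dots,j$ are regular and do not activate $U$, then $Y'v=\pm e_{I'}$ for a set $I'$ determined by them. On $\Omega$ we then have $Y_jv=\pm e_{I'}e_{I_{j_0}}$, so a return requires $I_{j_0}=I'$. By independence, the probability that $\Omega$ holds and $j$ is a return is at most $2^{1-m}(1-\pi_0)^{j-j_0}$. By (\ref{eq:pi}), the sum over $j>j_0$ is at most $2^{1-m}/\pi_0\leq10r\delta=\eps/4$. Altogether, a return $j\geq JD$ exists with probability at most $\eps/2+o(1)$.

Now let $p(\mu)\in B$, and let $n$ be the number of activations of $U$ in the first $J'b$ excursions. The event $\{l\leq n\}$ is independent of $x_l^{-1}x_{l+1}$. By (\ref{eq:types}), the probability that $x_l^{-1}x_{l+1}\notin\bar\Sigma$ for some $l\leq n$ is therefore at most
$$\beta\,\E n\leq\beta r^2J'K\leq\eps/4.$$
Also $N>2n$. So with probability at least $1-3\eps/4-o(1)$, the first $J'b$ excursions are regular, there is no return $j\geq JD$, and the sum $E_0+\dots+E_n$ is direct by Lemma \ref{lem:alg}.1. Then each $Y_jv$ with $JD\leq j\leq J'b$ either lies in $E_1+\dots+E_n$ or equals $\pm e_I$ with $I\neq\emptyset$. The span of these vectors does not contain $v=e_\emptyset$.
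\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\noindent\emph{Step 1: approximation of $Z$.}
We construct disjoint compact sets $A_n,B_n\subset\Delta$ such that each $p\in Z$ lies in infinitely many $A_n$, and each $p\in\Delta\setminus Z$ lies in all but finitely many $B_n$.

Write $Z=\bigcap_jO_j$ with decreasing open sets $O_j\subseteq\Delta$. Put
$$\varphi_n(p):=\sum_{j=1}^n\min\bigl\{1,\ n\operatorname{dist}(p,\Delta\setminus O_j)\bigr\},$$
where the distance to the empty set is infinite. These functions are continuous and increase with $n$. The sequence $\varphi_n(p)$ tends to infinity if $p\in Z$, and it is eventually constant otherwise. So, with $\Delta_n:=\{p\in\Delta:\min_ip_i\geq1/n\}$, we can take
$$A_n:=\Delta_n\cap\{\varphi_{n+1}-\varphi_n\geq2^{-n}\},\qquad B_n:=\Delta_n\cap\{\varphi_{n+1}=\varphi_n\}.$$

\noindent\emph{Step 2: the group.}
Put $J_n:=J(n,2^{-n-1})$ and $b_0:=1$. We define $b_n$, $W_n$, $v_n$ and the marks of \emph{level $n$} recursively. Let $M_n$ be the dimension of $W_{<n}:=W_1\otimes\dots\otimes W_{n-1}$, with $M_1=1$. Apply Theorem \ref{thm:level} with $r=n$, $\eps=2^{-n-1}$, the sets $A_n,B_n$, and
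$$D=D_n:=2nJ_nb_{n-1},\qquad J':=2(n+1)J_{n+1}^2,\qquad\kappa=\kappa_n:=\frac1{nM_n^2}.$$
Then $J'b_n=J_{n+1}D_{n+1}$. So the time windows in statement 2 of that theorem are the adjacent intervals $[J_nD_n,J_{n+1}D_{n+1}]$.

Let $W$ be the union of the spaces $W_{<n}$, where $W_{<n}$ is embedded in $W_{<n+1}$ by $f\mapsto f\otimes v_n$. Put $v:=v_1\otimes v_2\otimes\cdots$. The labels of level $n$ act on $W$ through the $n$-th factor. Let $\lambda$ consist of the marks of all levels, together with one more mark on the ray $(3,-)$ at distance $1$, labelled by the translation $\tau:f\mapsto f+v$. Thus $G$ is a group of affine maps of $W$. We set $\Gamma_Z:=\Gamma(\lambda)$.

The labelling is sparse. Condition (S1) holds because $D_{n+1}\geq2b_n$. For (S2), note that $\tau$ has order three, and that the labels on any other ray are involutions commuting up to sign. So $j$ of them generate a group of order at most $2^{j+1}$.

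The group $G$ is locally finite, since $\tau$ and the labels of level less than $n$ lie in a copy of $W_{<n}\rtimes\mathrm{GL}(W_{<n})$. Consider finitely many elements of $\ker\theta$, given by words of length at most $R$. They fix each $x$ with $|x|>5R$, and by (\ref{eq:far}) they act on $G\times\{x\}$ by powers of a single label. So the group they generate embeds in the product of an abelian group of exponent dividing $6$ and the group $G^V\rtimes\mathrm{Sym}(V)$, where $V=\{|x|\leq5R\}$. Both factors are locally finite. Hence $\ker\theta$ is locally finite.

\medskip\noindent\emph{Step 3: reduction to the induced walk.}
Words with the same image in $\Gamma_Z$ are equivalent. Indeed, they induce the same permutation of $\X$. To compare $L_i(\cdot,a)$, apply (\ref{eq:far}) with $x=y-a$ to a sufficiently distant mark $y$ on $(i,+)$, whose label has order two.

Let a standard measure on $\Gamma_Z$ be given. Choose a word $w$ for each element of its support, and split the mass of the element equally between $w$ and $w^{-1}$. This gives a symmetric lift $\mu$ to $\F$ with the same vector $p(\mu)$. By the previous paragraph, $\mu$ is $n$-admissible for all large $n$. In view of Theorem \ref{thm:transfer}, (F1) and (F2), it remains to show that $h(\nu)=0$ if and only if $p(\mu)\in Z$.

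Let $g_j$ be the linear part of the affine map $Y_j$. The marks do not affect the motion of the particle. Hence $g_j=\bigotimes_nY_j^{(n)}$, where $Y^{(n)}$ is the induced walk for the marks of level $n$ alone. The translation part of $Y_j$ is a sum of vectors $\pm g'v$, one for each use of $\tau$, where $g'$ is the linear part of the partial product at that moment.

\medskip\noindent\emph{Step 4: $p(\mu)\in Z$ implies $h(\nu)=0$.}
Take a large $n$ with $p(\mu)\in A_n$. By Lemma \ref{lem:exc}.1, the first $b_n$ excursions use a mark of level greater than $n$ with probability $O(b_n/D_{n+1})=O(1/n)$, where the constant depends only on $\mu$. So with probability at least $1/4$ they use no such mark, and the event in Theorem \ref{thm:level}.3 occurs at level $n$ for some pair $(E,g)$.

In that case the translation part of $Y_{b_n}$ lies in $W_{<n}\otimes E$. Its linear part is determined by $g$ and an element of $\mathrm{GL}(W_{<n})$. Since $v_n\in E$, we have $\kappa_nb_n\geq1$, that is, $M_n^2\leq b_n/n$. So with probability at least $1/4$, the element $Y_{b_n}$ lies in a deterministic set $\mathcal A_n$ with
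$$\log|\mathcal A_n|\leq\kappa_nb_n+(M_n\kappa_nb_n+M_n^2)\log3\leq4b_n/n.$$
This holds for infinitely many $n$. If $h:=h(\nu)$ were positive, then along these $n$ we would get from (F1)
$$\P[Y_{b_n}\in\mathcal A_n]\leq\P\bigl[\nu^{*b_n}(Y_{b_n})>e^{-hb_n/2}\bigr]+|\mathcal A_n|\,e^{-hb_n/2}\to0,$$
a contradiction.

\medskip\noindent\emph{Step 5: $p(\mu)\notin Z$ implies $h(\nu)>0$.}
Choose $n_0$ such that $\mu$ is $n$-admissible and $p(\mu)\in B_n$ for all $n\geq n_0$. By Theorem \ref{thm:level}.2, the following holds with probability at least $1-\sum_{n\geq1}2^{-n-1}=1/2$. For every $n\geq n_0$ there is a linear functional $\psi_n$ on $W_n$ with
$$\psi_n(v_n)=1\quad\text{and}\quad\psi_n\bigl(Y_j^{(n)}v_n\bigr)=0\ \text{ for }J_nD_n\leq j\leq J_{n+1}D_{n+1}.$$
For $n<n_0$ choose any $\psi_n$ with $\psi_n(v_n)=1$. Then $\psi=\bigotimes_n\psi_n$ is a well-defined functional on $W$. It satisfies $\psi(v)=1$, and $\psi(g_jv)=0$ for all $j\geq J_{n_0}D_{n_0}$, because each such $j$ lies in one of the windows. Thus
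\begin{equation}\label{eq:indep}
\P\bigl[v\notin\spn\{g_jv:j\geq J_{n_0}D_{n_0}\}\bigr]\geq1/2.
\end{equation}

The measure $\nu$ is symmetric, and $\tau$ is a product of elements of its support. So there are an even integer $T\geq J_{n_0}D_{n_0}$ and $\beta>0$ with $\nu^{*T}(1)\geq\beta$ and $\nu^{*T}(\tau^2)\geq\beta$. We sample the increments $Y_{jT}^{-1}Y_{(j+1)T}$ independently as follows. With probability $2\beta$ the index $j$ is \emph{special}, and the increment is $\tau^{2\eta_j}$, where $\eta_j\in\{0,1\}$ is an independent fair bit. Otherwise the increment is drawn from the normalized remaining mass of $\nu^{*T}$.

Let $\mathcal F$ be generated by the set of special indices and by the increments at the other indices. The linear parts $g_{jT}$ are $\mathcal F$-measurable. The translation part of $Y_{tT}$ is the sum of an $\mathcal F$-measurable vector and
$$\sum_{j<t,\ j\text{ special}}2\eta_j\,g_{jT}v.$$
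Call $j$ \emph{good} if it is special and $g_{jT}v\notin\spn\{g_{lT}v:l>j,\ l\text{ special},\ l\geq j+2\}$. This is an $\mathcal F$-measurable event. If $j$ is special, then $g_{(j+1)T}=g_{jT}$. Applying (\ref{eq:indep}) to the walk after time $(j+1)T$, we see that $j$ is good with probability at least $\beta$.

The vectors $g_{jT}v$ with $j$ good and even are linearly independent, since none of them lies in the span of the later ones. So, given $\mathcal F$ and all other bits, $Y_{tT}$ determines the bits $\eta_j$ with $j<t$ good and even. Therefore $H(Y_{tT})\geq\frac12\beta t\log2$, and
$$h(\nu)\geq\frac{\beta\log2}{2T}>0.$$
This finishes the proof of Theorem \ref{thm:main}.\hfill$\Box$

\subsection{Proof of Corollaries \ref{cor:gen} and \ref{cor:disc}}

We take $k=3$. Every $\Gamma_Z$ is an extension of $\Z^3$ by a locally finite normal subgroup, and is therefore elementary amenable.

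\begin{proof}[Proof of Corollary \ref{cor:gen}]
Let $S:=\{s_1^{\pm1},s_2^{\pm1},s_3^{\pm1}\}$ and $S':=S\cup\{s_1^{\pm2}\}$. By (\ref{eq:p}), the uniform measures on these sets have the vectors $(\frac13,\frac13,\frac13)$ and $(\frac57,\frac17,\frac17)$. Apply Theorem \ref{thm:main} with $Z$ consisting of the first point, and then with $Z$ consisting of the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Let $Z:=\Delta\setminus\mathbb Q^3$ and consider $\Gamma_Z$. If $\mu$ has rational weights, then $p(\mu)$ is rational. This gives statement 2.

For fixed $p\in\Delta$, the condition $p(\mu)=p$ is the linear system
$$\sum_{\gamma\in S}\mu(\gamma)\bigl(\theta_i(\gamma)^2-p_i\|\theta(\gamma)\|_2^2\bigr)=0,\qquad i=1,2,3.$$
Suppose that it holds on all of $\mathcal P(S)$. Then each bracket vanishes, so the vectors $(|\theta_i(\gamma)|)_{i}$, $\gamma\in S$, are integer multiples of one primitive vector. Hence $\theta(S)$ spans a space of dimension at most one modulo $2$. This is impossible, because $\theta(S)$ generates $\Z^3$. So each of the countably many rational $p$ is attained only on a null set of $\mathcal P(S)$, which gives statement 1.

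Thus $h$ and $\ell$ vanish on a dense subset of $\mathcal P(S)$ and are positive at all measures with rational weights. This gives statement 3.
\end{proof}

\end{document}
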